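\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\step}[1]{\par\medskip\noindent{\it #1}\par\smallskip}

\title[Global controllability with fractional dissipation]{Navier--Stokes and semilinear heat equations with fractional dissipation: Global controllability and optimal cost}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

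\begin{abstract}
We solve J.-L.~Lions' global controllability problem for the no-slip Navier--Stokes equations whose viscous term contains a fractional Laplacian and has order greater than one. In any bounded Lipschitz domain of $\R^n$, $n\ge2$, every velocity field of finite energy can be brought exactly to rest in an arbitrarily short time. The control acts on an arbitrary open set, inside the domain or away from it, and the small-time rate of its cost is optimal. We also prove that the semilinear fractional heat equation is globally controllable to trajectories with no growth or sign condition on the nonlinearity, which is false for the classical heat equation. The main tool is a quantitative Runge approximation for the fractional Laplacian, by which a localized control imitates a damping force spread over the whole domain.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

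This paper concerns the global controllability of nonlinear parabolic equations with nonlocal dissipation. Let $\Omega\subset\R^n$ be a bounded Lipschitz domain and let $T>0$. A subscript $T$ on a set denotes its product with $(0,T)$. Given $\nu\ge0$, $\kappa>0$ and $s\in(0,\infty)\setminus\N$, put
\[
\cL:=-\nu\Delta+\kappa(-\Delta)^s,\qquad
\sigma:=\begin{cases}s&\text{if }\nu=0,\\ \max\{s,1\}&\text{if }\nu>0.\end{cases}
\]
Here $(-\Delta)^s$ is the Fourier multiplier $|\xi|^{2s}$ on $\R^n$, so $\cL$ has order $2\sigma$. For $n\ge2$, we consider the Navier--Stokes system
\begin{equation}\label{NS}
\begin{cases}
\p_tu+\cL u+u\cdot\nabla u+\nabla p=h,\quad \operatorname{div}u=0&\text{in }\Omega_T,\\
u=f&\text{in }(\R^n\setminus\Omega)_T,\\
u=u_0&\text{in }\Omega\times\{0\}.
\end{cases}
\end{equation}
It includes the hypodissipative equations ($\nu=0$, $s<1$), hyperviscous equations of the type introduced in \cite{Lio69} (such as $n=3$, $s=5/4$), and the usual equations with a nonlocal eddy viscosity ($\nu>0$, $s<1$), see \cite{Che06}.

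A \emph{control region} is a nonempty bounded open set $\omega$ of one of two kinds.
\begin{itemize}
\item \emph{Interior control:} $\omega\subset\Omega$. Then $f=0$ and the control is $h$.
\item \emph{Exterior control:} $\overline\omega\cap\overline\Omega=\emptyset$. Then $h=0$ and the control is $f$, which in \eqref{NS} is required to be divergence free.
\end{itemize}
Controls belong to $L^\infty(0,T;L^2(\R^n))$ and vanish outside $\omega_T$. In both cases the Dirichlet condition is homogeneous along the whole of $\p\Omega$. For $\sigma>1/2$ it contains the no-slip condition in the sense of traces.

J.-L.~Lions asked whether a localized control can steer a viscous fluid which adheres to the wall from \emph{any} initial state to rest, or close to any other state, in \emph{any} positive time; see \cite{Lio91} and the account in \cite{CMS20}. We answer both questions for \eqref{NS}.

Our method comes from inverse problems. Kow--Lin--Wang \cite{KLW22} solved the Calder\'on problem for the fractional wave equation by showing that exterior data on a small set drive the solution close to any function in $L^2(\Omega_T)$. They obtained this \emph{Runge approximation} by duality from the \emph{strong uniqueness} of $(-\Delta)^s$, and quantified it by propagation of smallness in the Caffarelli--Silvestre extension \cite{CS07}. This line of argument goes back to \cite{GSU20,RS20a,RS20b}, and the approximation phenomenon to \cite{DSV17}. We apply it to the force exerted by the control rather than to the solution. It then does not depend on the equation, and can be used for nonlinear problems with large data.

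Let $H$ be the closure in $L^2(\Omega)$ of the divergence-free fields in $C_c^\infty(\Omega)$, and write $\|\cdot\|$ for the norm of $L^2(\Omega)$. Leray--Hopf solutions are defined in Section~\ref{sec:forward}. Our first main result is the following.

\begin{thm}[Global null controllability]\label{thm:null}
Let $n\ge2$ and $\sigma>1/2$, and let $\omega$ be any control region. For every $T>0$ and $u_0\in H$ there are a control and a Leray--Hopf solution of \eqref{NS} such that $u(T)=0$ in $\Omega$. The control satisfies
\[
\|h\|_{L^\infty(0,T;L^2)}\le C_T\big(\|u_0\|+\|u_0\|^2\big),
\quad\text{respectively}\quad
\|f\|_{L^\infty(0,T;L^2)}\le C_T\|u_0\|,
\]
where $C_T=\exp\big(C(1+T^{-\frac1{2\sigma-1}})\big)$ and $C$ depends only on $n,s,\nu,\kappa,\Omega,\omega$.
\end{thm}

When $\nu>0$, the theorem applies to every noninteger $s>0$ and to arbitrarily small $\kappa>0$. Since uniqueness of Leray--Hopf solutions is not available in general, it asserts the existence of one controlled solution, as in \cite{CMS20}. In the exterior case more is true: the control is given by a linear feedback independent of $u_0$, which brings \emph{every} Leray--Hopf solution of the closed-loop system to rest (Remark~\ref{rmk:feedback}).

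The proof rests on a Runge approximation of plane waves of frequency at most $\mu$ at the cost $e^{C\mu}$. With it, the control imitates a damping of all these frequencies throughout $\Omega$. The energy then decays at the rate $\mu^{2\sigma}$ whatever the size of the data, because convection does no work. This decay outweighs the cost when $2\sigma>1$.

The qualitative form of the same approximation answers the second question, with no restriction on the order.

\begin{thm}[Global approximate controllability]\label{thm:approx}
Let $n\ge2$ and $\sigma>0$, and let $\omega$ be any control region. For all $T,\eps>0$ and $u_0,u_1\in H$ there are a control and a Leray--Hopf solution of \eqref{NS} with $\|u(T)-u_1\|\le\eps$.
\end{thm}

Our third result shows that the estimate in Theorem~\ref{thm:null} has the optimal rate and the optimal range of $\sigma$. Let $\mathfrak C(T)\in[0,\infty]$ be the infimum of all $\Theta\ge0$ with the following property: every sufficiently small $u_0\in H$ admits a control of norm at most $\Theta\|u_0\|$ in $L^\infty(0,T;L^2)$ and a Leray--Hopf solution with $u(T)=0$.

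\begin{thm}[Optimal cost]\label{thm:cost}
Let $n\ge2$ and let $\omega$ be a control region with $\Omega\not\subset\overline\omega$. There are $c,C,T_0>0$ such that the following holds.
\begin{enumerate}
\item If $\sigma>1/2$, then $\exp\big(cT^{-\frac1{2\sigma-1}}\big)\le\mathfrak C(T)\le\exp\big(CT^{-\frac1{2\sigma-1}}\big)$ for $0<T\le T_0$.
\item If $\sigma<1/2$, or if $\sigma=1/2$ and $T\le T_0$, then $\mathfrak C(T)=\infty$.
\end{enumerate}
\end{thm}

The method does not require the nonlinearity to conserve energy. For $n\ge1$, consider the scalar equation
\begin{equation}\label{SL}
\begin{cases}
\p_tu+\cL u+g(x,t,u)=h&\text{in }\Omega_T,\\
u=f&\text{in }(\R^n\setminus\Omega)_T,\\
u=u_0&\text{in }\Omega\times\{0\}.
\end{cases}
\end{equation}
We only assume that $g$ is measurable, that $g(\cdot,\cdot,0)$ is bounded, and that $g$ is locally Lipschitz in its last variable, uniformly in $(x,t)$.

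\begin{thm}[Arbitrary nonlinearities]\label{thm:semilinear}
Let $0<s<1$ and $\sigma>1/2$. Let $\omega$ be any control region, let $T>0$, and let $\bar u$ be a bounded solution of \eqref{SL} on $[0,T]$ with $h=f=0$ and any initial value. For every $u_0\in L^\infty(\Omega)$ and $\eps>0$ there is a bounded control such that \eqref{SL} has a unique bounded solution on $[0,T]$, and
\[
u(T)=\bar u(T)\ \text{ in }\Omega,\qquad
|u-\bar u|\le\|u_0-\bar u(0)\|_{L^\infty(\Omega)}+\eps\ \text{ a.e. in }(\Omega\setminus\omega)_T.
\]
\end{thm}

For example, if $1/2<s<1$, the equations $\p_tu+(-\Delta)^su=u^2$ and $\p_tu+(-\Delta)^su=e^u-1$ are globally null controllable in every positive time.

Let us compare these results with their local counterparts, where $\kappa=0$. For the Navier--Stokes equations, local exact controllability with the no-slip condition is proved in \cite{FGIP04}, and local finite-time feedback stabilization in the plane in \cite{Xia23}. Global results were obtained on surfaces without boundary \cite{CF96} and under Navier slip conditions \cite{Cor96,CMS20}. For the no-slip condition, the closest global result is \cite{CMSZ19}, which treats a rectangle controlled on two sides with an additional small force distributed in the domain. The obstacle there is the boundary layer created by the return method. Our proof needs no analysis of boundary layers. It does, however, need $\kappa>0$, and we claim nothing for $\kappa=0$.

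For the classical semilinear heat equation, Fern\'andez-Cara--Zuazua \cite{FZ00} proved global null controllability when $g(0)=0$ and $g(z)=o(|z|\log^{3/2}|z|)$ at infinity; see also \cite{LeB20}. For every $p>2$ they also found nonlinearities of size $|z|\log^p|z|$ for which no control prevents blow-up. Theorem~\ref{thm:semilinear} shows that an arbitrarily small nonlocal term removes this obstruction.

In the nonlocal setting, the closest earlier work concerns the linear scalar equation. Its approximate controllability is studied in \cite{War19,RS20b}. Null controllability for $s>1/2$ is treated in one dimension in \cite{BH19,WZ18}. In smooth domains of any dimension it is treated in \cite{BWZ25}, with a control on the part of the boundary given by the multiplier condition; see also the survey \cite{BWZ21}. For the spectral fractional Laplacian, which is a different operator, the threshold $1/2$ appears in \cite{MZ06,Mil06,Koe20}. We know of no earlier controllability theorem for \eqref{NS} with $\kappa>0$, and of no earlier global one for \eqref{SL} without a growth condition.

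Besides the Runge approximation, we borrow three devices from control theory. Damping finitely many Fourier modes is the feedback of Azouani--Titi \cite{AT14}. Raising the frequency over shrinking time intervals is due to Lebeau--Robbiano \cite{LR95}, with feedback versions in \cite{CN17,Xia23}. Shifting the state by a function whose time derivative is absorbed in the control is familiar from Agrachev--Sarychev \cite{AS05}.

The remaining sections are arranged as follows. Section~\ref{sec:forward} and Appendix~\ref{app} treat the forward problems. In Section~\ref{sec:runge} we prove the Runge approximation and construct the feedback. Theorems~\ref{thm:null} and~\ref{thm:approx} are proved in Section~\ref{sec:NS}, Theorem~\ref{thm:cost} in Section~\ref{sec:cost}, and Theorem~\ref{thm:semilinear} in Section~\ref{sec:SL}.

\section{The forward problems}\label{sec:forward}

Unless stated otherwise, $c,C>0$ depend only on $n,s,\nu,\kappa,\Omega,\omega$ and may change from line to line. We write $(\cdot,\cdot)$ for the inner product of $L^2(\Omega)$. Functions given only on $\Omega$ are extended by zero.

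\subsection{Sobolev spaces}

The symbol $m(\xi)=\nu|\xi|^2+\kappa|\xi|^{2s}$ of $\cL$ satisfies $c|\xi|^{2\sigma}\le m(\xi)\le C(1+|\xi|)^{2\sigma}$. With the unitary Fourier transform, set
\[
\cE(v,w):=\int_{\R^n}m\,\hat v\cdot\overline{\hat w}\,d\xi,\qquad v,w\in H^\sigma=H^\sigma(\R^n).
\]
Fix an integer $\ell>2\sigma+n$. If $\psi$ is supported in a fixed bounded set, then $|\hat\psi(\xi)|\le C(1+|\xi|)^{-\ell}\|\psi\|_{C^\ell}$, and therefore
\begin{equation}\label{Lbound}
\|\cL\psi\|_{L^2(\R^n)}+\|\cL\psi\|_{L^\infty(\R^n)}\le C\|\psi\|_{C^\ell}.
\end{equation}
For compactly supported $\varphi\in L^2(\R^n)$ and $z\notin\operatorname{supp}\varphi$, we have the classical formula
\begin{equation}\label{kernel}
(-\Delta)^s\varphi(z)=c_{n,s}\int\frac{\varphi(x)}{|x-z|^{n+2s}}\,dx,\qquad
c_{n,s}=\frac{4^s\Gamma(\frac n2+s)}{\pi^{n/2}\Gamma(-s)}.
\end{equation}
The assumption $s\notin\N$ ensures that $c_{n,s}\ne0$.

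We work in two settings at once. In the \emph{scalar setting}, $\cV=C_c^\infty(\Omega;\R)$. In the \emph{solenoidal setting}, $n\ge2$ and $\cV=\{\psi\in C_c^\infty(\Omega;\R^n):\operatorname{div}\psi=0\}$. In both, $H$ and $V$ denote the closures of $\cV$ in $L^2(\Omega)$ and $H^\sigma$.

Fix an open cube $Q\supset\overline\Omega$ of side $L$. In the scalar setting, let $\{e_j\}$ be the real trigonometric orthonormal basis of $L^2(Q)$. In the solenoidal setting, let it be the corresponding basis of the periodic divergence-free fields of mean zero. A compactly supported divergence-free field has mean zero, so in both settings every $v\in H$ equals $\sum_j(v,e_j)e_j$ in $L^2(Q)$. Let $\xi_j\in\frac{2\pi}L\mathbb Z^n$ be the frequency of $e_j$. We can write
\begin{equation}\label{modes}
e_j=D_j\gamma_j,\qquad\gamma_j(x)=\sin(\xi_j\cdot x+b_j),
\end{equation}
with $b_j\in\R$ and $D_j$ as follows. In the scalar setting, $D_j$ is multiplication by a normalizing constant. In the solenoidal setting, $e_j=d_j\cos(\xi_j\cdot x+b_j)$ with $d_j\perp\xi_j\ne0$, and we take
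\[
D_j=M_j\nabla,\qquad M_j=|\xi_j|^{-2}\big(d_j\xi_j^{\top}-\xi_jd_j^{\top}\big).
\]
The matrices $M_j$ are uniformly bounded and antisymmetric. In particular, $D_j\varphi$ is divergence free for every scalar function $\varphi$.

For $\mu\ge1$, put $P_\mu v=\sum_{|\xi_j|\le\mu}(v,e_j)e_j$. This sum has at most $C\mu^n$ terms.

\begin{lem}\label{lem:basic}
Let $\sigma_1=\min\{\sigma,1\}$ and $\Sigma_\delta=\{x\in\Omega:\operatorname{dist}(x,\p\Omega)<\delta\}$. For $v\in V$, $\mu\ge1$ and $0<\delta\le1$,
\begin{gather}
c\|v\|_{H^\sigma}^2\le\cE(v,v)\le C\|v\|_{H^\sigma}^2,\label{equiv}\\
\|v-P_\mu v\|\le C\mu^{-\sigma}\|v\|_{H^\sigma},\label{tail}\\
\|v\|_{L^1(\Sigma_\delta)}\le C\delta^{\sigma_1+\frac12}\|v\|_{H^\sigma}.\label{strip}
\end{gather}
\end{lem}

\begin{proof}
Since $\|\hat v\|_{L^\infty}\le C\|v\|$, a small fixed ball around $\xi=0$ carries at most half of $\int|\hat v|^2$. This gives \eqref{equiv}.

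Multiplication by a cutoff in $C_c^\infty(Q)$ equal to one on $\Omega$ maps $H^\sigma$ boundedly into the periodic Sobolev space of order $\sigma$. This is clear for integer orders and follows by interpolation for the others. Parseval's identity now gives \eqref{tail}.

As $\Omega$ is Lipschitz, $|\Sigma_\delta|\le C\delta$, and $|B(x,2\delta)\setminus\overline\Omega|\ge c\delta^n$ for $x\in\Sigma_\delta$. Since $v$ vanishes outside $\overline\Omega$,
\[
\int_{\Sigma_\delta}|v|^2\,dx\le C\delta^{-n}\int_{|y|<2\delta}\|v(\cdot+y)-v\|_{L^2(\R^n)}^2\,dy\le C\delta^{2\sigma_1}\|v\|_{H^\sigma}^2,
\]
where we used $|e^{i\xi\cdot y}-1|\le2(|\xi||y|)^{\sigma_1}$. The Cauchy--Schwarz inequality gives \eqref{strip}.
\end{proof}

\subsection{The Navier--Stokes equations}

From now on $u$ denotes the part of the unknown in $\Omega$, extended by zero, so that the unknown on $\R^n$ is $u+f$. Both \eqref{NS} and \eqref{SL} then become problems with zero exterior data and force
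\begin{equation}\label{force}
F=h-(\cL f)|_\Omega.
\end{equation}
In the exterior case, \eqref{kernel} gives $\|F(t)\|_{L^\infty(\Omega)}\le C\|f(t)\|_{L^2(\R^n)}$.

\begin{defi}[Leray--Hopf solutions]
Let $F\in L^\infty(0,T;L^2(\Omega))$ and $u_0\in H$. A Leray--Hopf solution is a weakly continuous map $u:[0,T]\to H$ with $u\in L^2(0,T;V)$ such that
\begin{equation}\label{weak}
(u(t),\psi)=(u_0,\psi)+\int_0^t\big[-\cE(u,\psi)+(u\cdot\nabla\psi,u)+(F,\psi)\big]\,dr
\end{equation}
for all $\psi\in\cV$ and $t\in[0,T]$, and
\begin{equation}\label{energy}
\|u(t)\|^2+2\int_{t'}^t\cE(u,u)\,dr\le\|u(t')\|^2+2\int_{t'}^t(F,u)\,dr
\end{equation}
for $t'=0$ and almost every $t'\in(0,T)$, and all $t\in[t',T]$.
\end{defi}

The same definition is used on other time intervals. Solutions on adjacent intervals which agree at the common endpoint can be concatenated, by adding the relations \eqref{weak} and \eqref{energy}. Summing \eqref{weak} over fine partitions shows that it extends to smooth time-dependent $\psi$ with values in $\cV$, with the additional term $(u,\p_t\psi)$ in the integral. Also, \eqref{energy} implies
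\begin{equation}\label{apriori}
\sup_{0\le t\le T}\|u(t)\|\le\|u_0\|+2\int_0^T\|F\|\,dt.
\end{equation}

A \emph{Galerkin sequence} is an increasing sequence of finite-dimensional spaces $\cV_N\subset\cV$ whose union is dense in $\cV$ for the $C^\ell$ norm. Such sequences exist by separability, and $\cV_1$ may be required to contain any given finite subset of $\cV$. Let $\Pi_N$ be the $L^2$-orthogonal projection onto $\cV_N$. The following form of the Leray--Hopf construction is proved in Appendix~\ref{app}.

\begin{lem}[Compactness]\label{lem:compact}
Let $u_0\in H$ and let $F_N$ be bounded in $L^\infty(0,T;L^2(\Omega))$. Suppose that $u_N\in C^1([0,T];\cV_N)$ satisfies $u_N(0)=\Pi_Nu_0$ and
\begin{equation}\label{galerkin}
(\p_tu_N+\cL u_N+u_N\cdot\nabla u_N,\psi)=(F_N,\psi)\quad\text{for all }\psi\in\cV_N.
\end{equation}
Then, along a subsequence, $F_N$ has a weak-$*$ limit $F$ and $u_N(t)\rightharpoonup u(t)$ in $H$ for every $t\in[0,T]$, where $u$ is a Leray--Hopf solution with force $F$ and initial value $u_0$.
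\end{lem}

\subsection{The semilinear heat equation}

In this subsection the setting is scalar, $0<s<1$ and $\sigma>1/2$. Let $S(t)$ be the semigroup on $L^2(\Omega)$ associated with the form $\cE$ on $V$. For $w_0\in L^2(\Omega)$ and $F\in L^2(\Omega_T)$, the problem $\p_tw+\cL w=F$, $w(0)=w_0$, has a unique solution in $L^2(0,T;V)\cap H^1(0,T;V^*)\subset C([0,T];H)$. It satisfies the energy identity and Duhamel's formula. By contraction, the same holds if $F$ depends on $w$ in a globally Lipschitz way in $L^2(\Omega)$.

A \emph{bounded solution} of \eqref{SL} is a solution in this class, with the force \eqref{force}, which also belongs to $L^\infty(\Omega_T)$. There is at most one, by the energy identity and Gronwall's inequality.

The semigroup $S(t)$ is that of the L\'evy process with exponent $m$, killed on leaving $\Omega$ \cite[Section 4.4]{FOT11}. Hence $|S(t)v|\le p_t*|v|$, where $p_t$ is the probability density with characteristic function $e^{-tm}$. Since $\|p_t\|_{L^\infty}\le Ct^{-n/(2\sigma)}$, the norm of $S(t):L^q\to L^\infty$ is at most $Ct^{-n/(2\sigma q)}$. Taking $q=n+2$ and using H\"older's inequality in time, we obtain
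\begin{equation}\label{semigroup}
\|S(t)v\|_{L^\infty}\le\|v\|_{L^\infty},\qquad
\Big\|\int_0^tS(t-r)F(r)\,dr\Big\|_{L^\infty}\le C(T)\|F\|_{L^{n+2}(\Omega_t)}
\end{equation}
for $0\le t\le T$.

\section{Runge approximation of plane waves}\label{sec:runge}

Fix concentric balls $B_0=B(x_0,r_0)$ and $B=B(x_0,2r_0)$ with $\overline B\subset\omega$, and put $X=\overline\Omega\setminus B$. In the exterior case, $X=\overline\Omega$.

\subsection{Quantitative unique continuation}

We call a family of smooth functions on an open set $O\subset\R^d$ \emph{uniformly analytic} if, on every compact subset of $O$, all its members satisfy $|\p^\alpha U|\le C^{|\alpha|+1}|\alpha|!$ for all $\alpha$, with a common constant $C$. The next lemma is classical.

\begin{lem}[Propagation of smallness]\label{lem:small}
Consider a uniformly analytic family on a connected open set $O\subset\R^d$. Let $E_0\Subset O$ be an open ball and let $E\subset O$ be compact. There are $C>0$ and $\vartheta\in(0,1)$ such that every member $U$ satisfies
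\[
\sup_E|\p^\alpha U|\le C^{|\alpha|+1}|\alpha|!\,\big(\sup_{E_0}|U|\big)^\vartheta\quad\text{for all }\alpha.
\]
\end{lem}

\begin{proof}
Choose a connected compact set $E_1\subset O$ containing $E$ and the center of $E_0$. For small $\rho>0$, each $U$ extends holomorphically to the polydisc of radius $4\rho$ about any point of $E_1$, with a common bound that we normalize to one. We may assume that the cube of half-side $\rho$ concentric with $E_0$ lies in $E_0$.

By the two-constants theorem, a holomorphic function bounded by $1$ in $\{|\zeta|<4\rho\}$ and by $\eps\le1$ on $[-\rho,\rho]$ is bounded by $\eps^{\vartheta_0}$ in $\{|\zeta|\le2\rho\}$, for an absolute constant $\vartheta_0\in(0,1)$. Apply this in one variable after another. A bound $\eps$ on the real cube of half-side $\rho$ about $a\in E_1$ gives the bound $\eps^{\vartheta_0^d}$ on the closed polydisc of radius $2\rho$ about $a$. This polydisc contains the corresponding real cube about any $a'\in E_1$ with $|a'-a|\le\rho$. Every point of $E_1$ is reached in a bounded number of such steps, and Cauchy's estimates finish the proof.
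\end{proof}

Let $\mathscr M$ be the set of distributions of the form
\[
\langle v,\gamma\rangle=\sum_{|\alpha|\le1}\int_X\p^\alpha\gamma\,dv_\alpha,
\]
where the $v_\alpha$ are real measures on $X$ whose total variations add up to at most one. We measure the size of $(-\Delta)^sv$ in $B_0$ by
\[
\eta(v):=\sup\big\{\langle v,(-\Delta)^s\varphi\rangle:\ \varphi\in C_c^\infty(B_0;\R),\ \|\varphi\|_{C^{\ell+1}}\le1\big\}.
\]

\begin{prop}[Quantitative strong uniqueness]\label{prop:UCP}
There are $C>0$ and $\vartheta\in(0,1)$ such that
\[
|\langle v,e^{i\xi\cdot z}\rangle|\le Ce^{2|\xi|}\eta(v)^\vartheta\quad\text{for all }v\in\mathscr M,\ \xi\in\R^n.
\]
\end{prop}

\begin{proof}
We may take $x_0=0$. Write $\eta=\eta(v)$ and $\beta=n+2s$. By \eqref{kernel}, $\eta\le C$, so we may decrease $\vartheta$ from line to line. With $v$ acting in the variable $z$, define
\[
U(x,y):=\big\langle v,(|x-z|^2+y^2)^{-\beta/2}\big\rangle,\qquad (x,y)\in\R^{n+1}\setminus(X\times\{0\}).
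\]
For $s<1$ and $y>0$, the function $y^{2s}U$ is a multiple of the Caffarelli--Silvestre extension of $v$. The kernel and its gradient in $z$ are jointly real analytic away from the singularity, and $X$ is compact. Hence the functions $U$, for $v\in\mathscr M$, form a uniformly analytic family.

\step{Step 1. Smallness on the hyperplane.}
Let $U_0=U(\cdot,0)$ on $B$. By \eqref{kernel},
\[
\Big|\int U_0\varphi\,dx\Big|\le C\eta\|\varphi\|_{C^{\ell+1}}\quad\text{for }\varphi\in C_c^\infty(B_0).
\]
Take for $\varphi$ a mollifier of radius $\rho<r_0/2$ centered at $x$, where $|x|\le r_0/2$. As $|\nabla U_0|\le C$ on $B_0$, we get $|U_0(x)|\le C\rho+C\rho^{-n-\ell-1}\eta$. Optimizing in $\rho$ gives $|U_0(x)|\le C\eta^\vartheta$. Lemma~\ref{lem:small}, applied in $B$, then yields
\begin{equation}\label{U0}
|\p^\alpha U_0(x)|\le C^{|\alpha|+1}|\alpha|!\,\eta^\vartheta\quad\text{for }|x|\le r_0/2.
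\end{equation}

\step{Step 2. Smallness near the origin of $\R^{n+1}$.}
The function $U$ is even in $y$, and differentiation of the kernel shows that
\[
\Delta_xU+\p_y^2U+\frac{1+2s}{y}\p_yU=0.
\]
In a neighborhood of the origin independent of $v$, we have a convergent expansion $U=\sum_{j\ge0}U_j(x)y^{2j}$. The equation gives $2j(2j+2s)U_j=-\Delta U_{j-1}$. Together with \eqref{U0}, this implies
\[
|U_j|\le\frac{|\Delta^jU_0|}{(2j)!}\le C^{2j+1}\eta^\vartheta.
\]
Thus $|U|\le C\eta^\vartheta$ in a ball about the origin of $\R^{n+1}$ whose radius does not depend on $v$.

\step{Step 3. Smallness on the plane $y=1$.}
To treat this unbounded set we use the inversion $\iota(Z)=(0,-1)+Z/|Z|^2$ of $\R^{n+1}$. For $z\in\R^n$, let $z^*=(z,1)/(1+|z|^2)$. Then
\[
|\iota(Z)-(z,0)|=(1+|z|^2)^{1/2}\,\frac{|Z-z^*|}{|Z|}.
\]
Put $X^*=\{z^*:z\in X\}$. The functions
\[
U^*(Z):=\big\langle v,(1+|z|^2)^{-\beta/2}|Z-z^*|^{-\beta}\big\rangle
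\]
form a uniformly analytic family on $O=\R^{n+1}\setminus X^*$, and $U(\iota(Z))=|Z|^\beta U^*(Z)$ for $Z\in O\setminus\{0\}$.

The set $X^*$ is a compact subset of the sphere $\{|Z|^2=Z_{n+1}\}$ and omits the point $0$ of this sphere. So $O$ is connected. The sphere $E=\{2|Z|^2=Z_{n+1}\}$ meets the first one only at $0$, and hence $E\subset O$. Since $\iota(0,1)=0$, Step 2 gives $|U^*|\le C\eta^\vartheta$ in a fixed ball about $(0,1)$. By Lemma~\ref{lem:small}, a bound of the same form holds on $E$. The point $Z=(x,2)/(4+|x|^2)$ lies in $E$ and satisfies $\iota(Z)=(x,1)$. Consequently,
\begin{equation}\label{plane}
|U(x,1)|\le C(4+|x|^2)^{-\beta/2}\eta^\vartheta\quad\text{for all }x\in\R^n.
\end{equation}

\step{Step 4. Deconvolution.}
By Fubini's theorem, $\int U(x,1)e^{i\xi\cdot x}\,dx=J(\xi)\langle v,e^{i\xi\cdot z}\rangle$, where
\[
J(\xi)=\int_{\R^n}\frac{e^{i\xi\cdot x}\,dx}{(1+|x|^2)^{\beta/2}}
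=\frac{\pi^{n/2}}{\Gamma(\beta/2)}\int_0^\infty t^{s-1}e^{-t-|\xi|^2/(4t)}\,dt.
\]
Restricting the last integral to $|\xi|+1\le t\le|\xi|+2$ gives $J(\xi)\ge ce^{-2|\xi|}$. The right-hand side of \eqref{plane} is integrable because $\beta>n$, and the proposition follows.
\end{proof}

\subsection{Quantitative and qualitative Runge approximation}

\begin{thm}[Quantitative Runge approximation]\label{thm:runge}
Let $\mu\ge1$ and $\gamma(x)=\sin(\xi\cdot x+b)$, with $|\xi|\le\mu$ and $b\in\R$. There is $\varphi\in C_c^\infty(B_0;\R)$ such that
\[
\max_{|\alpha|\le1}\sup_X\big|\p^\alpha\big((-\Delta)^s\varphi-\gamma\big)\big|\le e^{-\mu},\qquad\|\varphi\|_{C^{\ell+1}}\le e^{C\mu}.
\]
\end{thm}

\begin{proof}
For any $a>0$ we have $\eta^\vartheta\le a^\vartheta+a^{\vartheta-1}\eta$. Taking for $a^\vartheta$ a small multiple of $e^{-3\mu}$, we deduce from Proposition~\ref{prop:UCP} that, for some constant $C'$,
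\begin{equation}\label{dual}
\langle v,\gamma\rangle\le\tfrac12e^{-\mu}+e^{C'\mu}\eta(v)\quad\text{for all }v\in\mathscr M.
\end{equation}
Identify a smooth function with its $1$-jet in $C(X)^{n+1}$, equipped with the maximum norm. The elements of the unit ball of the dual space act on smooth functions as elements of $\mathscr M$. Consider the convex set of all $(-\Delta)^s\varphi$ with $\varphi\in C_c^\infty(B_0;\R)$ and $\|\varphi\|_{C^{\ell+1}}\le e^{C'\mu}$. If it did not meet the open ball of radius $e^{-\mu}$ about $\gamma$, the Hahn--Banach theorem would provide $v\in\mathscr M$ with $\langle v,\gamma\rangle\ge e^{-\mu}+e^{C'\mu}\eta(v)$. This contradicts \eqref{dual}.
\end{proof}

For $|\xi_j|\le\mu$, let $\varphi_j$ be the function given by the theorem for $\gamma=\gamma_j$, and put $\Phi_j=\kappa^{-1}D_j\varphi_j\in C_c^\infty(B_0)$. In the solenoidal setting, $\Phi_j$ is divergence free. Outside $B$ we have $\cL\Phi_j=D_j(-\Delta)^s\varphi_j$. Hence, by \eqref{modes},
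\begin{equation}\label{Phi}
\|\cL\Phi_j-e_j\|_{L^\infty(\Omega\setminus B)}\le Ce^{-\mu},\qquad\|\Phi_j\|_{C^\ell}\le e^{C\mu}.
\end{equation}

\begin{cor}[Qualitative Runge approximation]\label{cor:runge}
Let $T,\eps>0$. In the scalar setting, let $1\le q<\infty$ and $F_*\in L^q(\Omega_T)$. In the solenoidal setting, let $q=2$ and $F_*\in L^2(0,T;H)$. There is a finite sum $\phi=\sum_jc_j(t)\Phi_j(x)$, with $c_j\in C_c^\infty((0,T))$ and $\Phi_j$ as above, such that
\[
\|\cL\phi+F_*\|_{L^q((\Omega\setminus B)_T)}\le\eps.
\]
\end{cor}

\begin{proof}
Approximate $-F_*$ in $L^q(\Omega_T)$ by a finite sum $\sum_jc_j(t)e_j(x)$ with $c_j\in C_c^\infty((0,T))$. Then keep this sum fixed and use \eqref{Phi} with $\mu$ large.
\end{proof}

\subsection{Construction of the feedback}\label{subsec:feedback}

In this subsection $\sigma>1/2$. We shall need to differentiate the feedback in time. The modes $e_j$ are not admissible test functions, so we replace them by compactly supported ones.

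\begin{prop}\label{prop:feedback}
There is $c_0>0$ with the following property. For every $\mu\ge1$ there are $\psi_j\in\cV$, $|\xi_j|\le\mu$, with $\|\psi_j\|_{C^\ell}\le e^{C\mu}$, and linear operators
\[
Rw=\sum_{|\xi_j|\le\mu}(w,\psi_j)\Phi_j,\qquad K:L^2(\Omega)\to L^\infty(\Omega),
\]
such that
\begin{gather}
Kw=\cL Rw\ \text{ in }\Omega\setminus B,\qquad
\|Rw\|_{C^\ell}+\|Kw\|_{L^\infty(\Omega)}\le e^{C\mu}\|w\|,\label{RK}\\
\cE(w,w)+a(Kw,w)\ge\frac a2\|w\|^2\quad\text{for }w\in V,\ 0\le a\le c_0\mu^{2\sigma}.\label{coercive}
\end{gather}
\end{prop}

\begin{proof}
Since $\sigma_1>1/2$, we can define $\delta\in(0,1]$ by $\delta^{\sigma_1-1/2}=\mu^{-n-\sigma}$. Choose $\chi\in C_c^\infty(\Omega)$ with $0\le\chi\le1$, $\chi=1$ near $\Omega\setminus\Sigma_\delta$, and $|\p^\alpha\chi|\le C_\alpha\delta^{-|\alpha|}$. Set
\[
\psi_j:=D_j(\chi\gamma_j)\in\cV.
\]
Then $\|\psi_j\|_{C^\ell}\le C(\mu/\delta)^{\ell+1}\le e^{C\mu}$. In $\Omega$, the difference $\psi_j-e_j$ is bounded by $C/\delta$ and vanishes outside $\Sigma_\delta$. By \eqref{strip},
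\begin{equation}\label{psie}
|(w,\psi_j-e_j)|\le C\mu^{-n-\sigma}\|w\|_{H^\sigma}\quad\text{for }w\in V.
\end{equation}
In particular, $|(w,\psi_j)|\le C\|w\|_{H^\sigma}$.

Let $\tilde e_j$ be equal to $e_j$ in $\Omega\cap B$ and to $\cL\Phi_j$ in $\Omega\setminus B$, and define
\[
Kw:=\sum_{|\xi_j|\le\mu}(w,\psi_j)\tilde e_j.
\]
Then \eqref{RK} follows from \eqref{Phi}. For $w\in V$, write
\[
Kw-w=\sum_{|\xi_j|\le\mu}(w,\psi_j)(\tilde e_j-e_j)+\sum_{|\xi_j|\le\mu}(w,\psi_j-e_j)e_j+(P_\mu w-w).
\]
By \eqref{Phi}, \eqref{psie} and \eqref{tail},
\[
\|Kw-w\|\le C(\mu^ne^{-\mu}+\mu^{-\sigma})\|w\|_{H^\sigma}\le C\mu^{-\sigma}\|w\|_{H^\sigma}.
\]
In view of \eqref{equiv}, there is $c_0>0$ such that $c_0\mu^{2\sigma}\|Kw-w\|^2\le\cE(w,w)$. Since $(Kw,w)\ge\frac12\|w\|^2-\frac12\|Kw-w\|^2$, this proves \eqref{coercive}.
\end{proof}

We shall use these operators on a sequence of shrinking time intervals. Given $A\ge1$ and $T>0$, define for $k\ge0$
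\[
\mu_k=2^k\mu_0,\qquad\lambda_k=c_0\mu_k^{2\sigma},\qquad\tau_k=\frac{4A\mu_k}{\lambda_k},\qquad t_k=\sum_{i<k}\tau_i,\qquad I_k=[t_k,t_{k+1}].
\]
Because $2\sigma>1$, the total length $T_*=\sum_k\tau_k$ equals $CA\mu_0^{1-2\sigma}$. We take for $\mu_0$ the smallest number in $[1,\infty)$ for which $T_*\le\min\{T,1\}$. Then
\begin{equation}\label{mu0}
\mu_0\le C(A)\big(1+T^{-\frac1{2\sigma-1}}\big).
\end{equation}
Fix $\theta\in C_c^\infty((0,1))$ with $0\le\theta\le1$ and $\int\theta=1/2$, and set $a_k(t)=\lambda_k\theta((t-t_k)/\tau_k)$. As $\lambda_k\tau_k\ge1$,
\begin{equation}\label{gain}
0\le a_k\le\lambda_k,\qquad|a_k'|\le C\lambda_k^2,\qquad\int_{I_k}a_k\,dt=2A\mu_k,
\end{equation}
with $C$ independent of $A$ and $T$. We write $R_k$ and $K_k$ for the operators of Proposition~\ref{prop:feedback} with $\mu=\mu_k$.

\section{Global controllability of the Navier--Stokes equations}\label{sec:NS}

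Throughout this section the setting is solenoidal.

\subsection{Decay on one time interval}

\begin{prop}\label{prop:step}
Let $\sigma>1/2$. There is $C_1>0$, independent of $A$, $T$ and $k$, with the following property. For every $y\in H$ there are a control on $I_k$ and a Leray--Hopf solution on $I_k$ such that $u(t_k)=y$,
\[
\|u(t_{k+1})\|\le e^{-A\mu_k}\|y\|,
\]
and, for almost every $t\in I_k$,
\[
\|h(t)\|\le e^{C_1\mu_k}(\|y\|+\|y\|^2),\quad\text{respectively}\quad\|f(t)\|_{L^2(\R^n)}\le e^{C_1\mu_k}\|y\|.
\]
In the exterior case, $f=a_kR_ku$.
\end{prop}

\begin{proof}
We omit the index $k$ from $\mu_k,a_k,R_k,K_k$. Choose a Galerkin sequence such that $\cV_1$ contains the $\psi_j$ and, in the interior case, the $\Phi_j$.

\step{Step 1. An auxiliary system.}
For $w$ with values in $\cV_N$, set
\[
\phi=aRw,\qquad u_N=w+\phi|_\Omega.
\]
In the exterior case $\phi|_\Omega=0$. In both cases $u_N$ takes values in $\cV_N$. Let $w$ solve the ordinary differential equation
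\begin{equation}\label{aux}
(\p_tw+\cL w+u_N\cdot\nabla w+aKw,\psi)=0\quad\text{for all }\psi\in\cV_N,\qquad w(t_k)=\Pi_Ny.
\end{equation}
Since $u_N$ is divergence free, $(u_N\cdot\nabla w,w)=0$. Taking $\psi=w$ and using \eqref{coercive}, we find $\frac d{dt}\|w\|^2\le-a\|w\|^2$. So $w$ exists on all of $I_k$, and by \eqref{gain}
\begin{equation}\label{wdecay}
\|w(t)\|\le\|y\|,\qquad\|w(t_{k+1})\|\le e^{-A\mu}\|y\|.
\end{equation}
By \eqref{RK},
\begin{equation}\label{phibound}
\|\phi\|_{C^\ell}+\|aKw\|+\|u_N\|\le e^{C\mu}\|y\|\quad\text{on }I_k.
\end{equation}
Note that $u_N=w$ at both endpoints of $I_k$, because $a$ vanishes there.

\step{Step 2. Exterior control.}
Here $\Omega\setminus B=\Omega$, so $aKw=\cL\phi$ in $\Omega$. Thus $u_N=w$ solves \eqref{galerkin} with $F_N=-\cL(aRu_N)|_\Omega$, and these forces are bounded uniformly in $N$. Let $u$ be the limit given by Lemma~\ref{lem:compact}. As $R$ has finite rank, $Ru_N(t)\to Ru(t)$ in $C^\ell$ for every $t$. So the limiting force is $-(\cL f)|_\Omega$ with $f=aRu$. This field is divergence free and supported in $B_0$. The required estimates follow from \eqref{wdecay} and \eqref{phibound} by weak lower semicontinuity.

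\step{Step 3. Interior control.}
By \eqref{aux}, the function $u_N=w+\phi$ solves \eqref{galerkin} with the force
\[
h_N=\p_t\phi+u_N\cdot\nabla\phi+(\cL\phi-aKw).
\]
This force vanishes in $\Omega\setminus B$ by \eqref{RK}. By \eqref{Lbound} and \eqref{phibound}, its last two terms have norm at most $e^{C\mu}(\|y\|+\|y\|^2)$. For the first term, write
\[
\p_t\phi=a'Rw+a\sum_{|\xi_j|\le\mu}(\p_tw,\psi_j)\Phi_j.
\]
Since $\psi_j\in\cV_N$, equation \eqref{aux} gives
\[
(\p_tw,\psi_j)=-(w,\cL\psi_j)+(u_N\cdot\nabla\psi_j,w)-(aKw,\psi_j).
\]
This is bounded by $e^{C\mu}(\|y\|+\|y\|^2)$. Using \eqref{Phi} and \eqref{gain}, we conclude that
\[
\|h_N(t)\|\le e^{C_1\mu}(\|y\|+\|y\|^2),
\]
uniformly in $N$. Now apply Lemma~\ref{lem:compact}. The weak-$*$ limit $h$ vanishes outside $B$ and obeys the same bound. The estimate at $t_{k+1}$ follows from \eqref{wdecay}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:null}}

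\begin{proof}[Proof of Theorem~\ref{thm:null}]
Take $A=C_1+1$. Apply Proposition~\ref{prop:step} successively on $I_0,I_1,\dots$, starting from $u_0$, and concatenate the solutions and the controls. Since $\mu_0+\dots+\mu_{k-1}=\mu_k-\mu_0$,
\[
\|u(t_k)\|\le e^{-A(\mu_k-\mu_0)}\|u_0\|.
\]
Hence, for almost every $t\in I_k$,
\begin{equation}\label{controlbound}
\|h(t)\|\le e^{A\mu_0-\mu_k}(\|u_0\|+\|u_0\|^2),\quad\text{resp.}\quad\|f(t)\|_{L^2(\R^n)}\le e^{A\mu_0-\mu_k}\|u_0\|.
\end{equation}
Applying \eqref{apriori} on $I_k$, we see that $\|u(t)\|\to0$ as $t\uparrow T_*$. Adding the energy inequalities shows that $u\in L^2(0,T_*;V)$.

Extend $u$ and the control by zero to $[T_*,T]$. The relations \eqref{weak} and \eqref{energy} persist as $t\uparrow T_*$, and hence for all $t\le T$. Thus $u$ is a Leray--Hopf solution on $[0,T]$ with $u(T)=0$. The estimate of the control follows from \eqref{controlbound} and \eqref{mu0}.
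\end{proof}

\begin{rmk}\label{rmk:feedback}
In the exterior case, the feedback $f=a_kR_ku$ on $I_k$ does not depend on $u_0$. Let $u$ be \emph{any} Leray--Hopf solution of the closed-loop system on $[0,T_*)$, and put $Y=\|u\|^2$ and $a=\sum_ka_k$. By \eqref{energy} and \eqref{coercive},
\[
Y(t)+\int_{t'}^taY\,dr\le Y(t')
\]
for $t'=0$ and almost every $t'<t$. In particular $Y(r)\ge Y(t)$ for almost every $r<t$, so $Y(t)\big(1+\int_{t'}^ta\big)\le Y(t')$. Multiplying these inequalities over finer and finer partitions by admissible times gives $Y(t)\le Y(0)\exp(-\int_0^ta)$. Therefore $u(t)\to0$ as $t\uparrow T_*$, and \eqref{controlbound} holds for this solution too.
\end{rmk}

\subsection{Proof of Theorem \ref{thm:approx}}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Choose $y_0,y_1\in\cV$ with $\|y_i-u_i\|\le\eps$. Let $\zeta(t)=\theta_0(t)y_0+\theta_1(t)y_1$, where the $\theta_i:[0,T]\to[0,1]$ are smooth, $\zeta(0)=y_0$ and $\zeta(T)=y_1$. By taking the supports of the $\theta_i$ short, we arrange that $\int_0^T\|\nabla\zeta\|_{L^\infty}\,dt\le1$.

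Let $F_*(t)$ be the orthogonal projection onto $H$ of $(\p_t\zeta+\cL\zeta+\zeta\cdot\nabla\zeta)|_\Omega$. For $\phi$ as in Corollary~\ref{cor:runge}, define $F=F_*$ in $\Omega\cap B$ and $F=-\cL\phi$ in $\Omega\setminus B$. We choose $\phi$ so that $\int_0^T\|F-F_*\|\,dt\le\eps$.

Take a Galerkin sequence such that $\cV_1$ contains $y_0$, $y_1$ and all $\phi(t)|_\Omega$. Put $u_N=\zeta+w+\phi|_\Omega$, where $w$ takes values in $\cV_N$ and solves
\[
(\p_tw+\cL w+u_N\cdot\nabla w+w\cdot\nabla\zeta,\psi)=(F-F_*,\psi)\quad\text{for all }\psi\in\cV_N,
\]
with $w(0)=\Pi_N(u_0-y_0)$. Testing with $w$ gives
\[
\frac12\frac d{dt}\|w\|^2\le\|\nabla\zeta\|_{L^\infty}\|w\|^2+\|F-F_*\|\,\|w\|.
\]
So $w$ exists on $[0,T]$ and $\|w\|\le2e\eps$. Hence $u_N(0)=\Pi_Nu_0$ and $\|u_N(T)-u_1\|\le7\eps$.

In the exterior case, $u_N$ solves \eqref{galerkin} with the force $F=-(\cL\phi)|_\Omega$, and the control is $f=\phi$. In the interior case, it solves \eqref{galerkin} with the force
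\[
h_N=F+\cL\phi+\p_t\phi+u_N\cdot\nabla\phi+\phi\cdot\nabla\zeta,
\]
which vanishes in $\Omega\setminus B$ and is bounded in $L^\infty(0,T;L^2(\Omega))$ uniformly in $N$. In both cases Lemma~\ref{lem:compact} yields a control and a Leray--Hopf solution with $\|u(T)-u_1\|\le7\eps$. Since $\eps$ was arbitrary, the theorem follows.
\end{proof}

\section{Optimality of the cost}\label{sec:cost}

We test the equation against a wave packet which is exponentially small on the control region. Wave packets were used for this purpose for the fractional heat equation in \cite{Koe20}.

\subsection{Special approximate solutions}

\begin{lem}\label{lem:packet}
Assume that $\Omega\not\subset\overline\omega$. There is $\mu_*\ge1$ such that, for all $\mu\ge\mu_*$ and $T>0$, there is a smooth divergence-free field $\psi$ on $\R^n\times[0,T]$, supported in $x$ in a compact subset of $\Omega\setminus\overline\omega$, with
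\[
\sup_{0\le t\le T}\|(\cL-\p_t)\psi\|_{L^2(\R^n)}\le Ce^{-c\mu},\qquad
\|\psi(0)\|\ge e^{-CT\mu^{2\sigma}}-Ce^{-c\mu}.
\]
The constants do not depend on $T$ or $\mu$.
\end{lem}

\begin{proof}
After a translation, $B(0,2\rho)\subset\Omega\setminus\overline\omega$ for some $\rho>0$. Let $\xi_0=(2\mu,0,\dots,0)$, and let $N\ge1$ be an integer to be chosen. Let $b$ be the convolution of the indicator of $B(\xi_0,3\mu/4)$ with $N$ mollifiers of radius $\mu/(4N)$. This is an Ehrenpreis cutoff: $0\le b\le1$, $b=1$ on $B(\xi_0,\mu/2)$, $b=0$ outside $B(\xi_0,\mu)$, and
\[
|\p_{\xi_i}^jb|\le(CN/\mu)^j\quad\text{for }0\le j\le N.
\]
Define $v(t)=\operatorname{Re}\mathcal F^{-1}\big(b\,e^{-(T-t)m}\big)$. Then $(\cL-\p_t)v=0$ in $\R^n\times[0,T]$.

Let $\xi\in B(\xi_0,\mu)$, and move one of its coordinates in a complex disc of radius $c\mu$. If $c$ is small, the argument of $\xi\cdot\xi$ stays small. So $m$ extends holomorphically to this disc, with $\operatorname{Re}m\ge0$ and $|m|\le C\mu^{2\sigma}$. Cauchy's estimates, the bound $j!\le N^j$ for $j\le N$, and Leibniz' rule give
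\[
\big|\p_{\xi_i}^N\big(b\,m^le^{-(T-t)m}\big)\big|\le C\mu^{2\sigma}(C_2N/\mu)^N,\qquad l=0,1,
\]
with $C_2$ independent of $N,\mu,T$. By Plancherel's theorem,
\[
\|x_i^N\p_t^lv\|_{L^2(\R^n)}\le C\mu^{2\sigma+n/2}(C_2N/\mu)^N.
\]
If $|x|\ge\rho$, then $|x_i|\ge\rho/\sqrt n$ for some $i$. Choosing $N=\lfloor\rho\mu/(eC_2\sqrt n)\rfloor$, we obtain for large $\mu$
\[
\|\p_t^lv\|_{L^2(\{|x|\ge\rho\})}\le Ce^{-c\mu},\qquad l=0,1.
\]

Let $\chi\in C_c^\infty(B(0,2\rho))$ be equal to one on $B(0,\rho)$. The norm of $(1-\chi)\p_t^lv$ in $H^{2\ell+2}$ is at most $C\mu^C$. By interpolation, with a smaller $c$,
\begin{equation}\label{offdiag}
\|(1-\chi)\p_t^lv\|_{H^{\ell+1}}\le Ce^{-c\mu},\qquad l=0,1.
\end{equation}
Put $D=(\p_2,-\p_1,0,\dots,0)$ and $\psi=D(\chi v)=Dv-D((1-\chi)v)$. The first estimate follows from \eqref{offdiag}, since $(\cL-\p_t)Dv=0$. On the support of $b$ we have $\xi_1\ge\mu$ and $m\le C\mu^{2\sigma}$. Hence $\|\p_1v(0)\|_{L^2(\R^n)}\ge e^{-CT\mu^{2\sigma}}$ for large $\mu$. Together with \eqref{offdiag}, this gives the second estimate.
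\end{proof}

\subsection{Proof of Theorem \ref{thm:cost}}

\begin{proof}[Proof of Theorem~\ref{thm:cost}]
The upper bound in (1) follows from Theorem~\ref{thm:null}. For the other assertions, let $\Theta<\infty$ have the property in the definition of $\mathfrak C(T)$, and let $\psi$ be given by Lemma~\ref{lem:packet}. We claim that
\begin{equation}\label{claim}
\|\psi(0)\|\le C(1+T)^2(1+\Theta)e^{-c\mu}.
\end{equation}
We may assume that $\psi(0)\ne0$. For small $\eps>0$, steer $u_0=\eps\psi(0)/\|\psi(0)\|$ to zero with a control of norm at most $\Theta\eps$. By \eqref{apriori},
\[
\|u(t)\|+\|f(t)\|_{L^2(\R^n)}\le C(1+T)(1+\Theta)\eps\quad\text{for almost every }t.
\]
Test the equation with $\psi$. Since $\psi$ vanishes on $\omega$ and $u(T)=0$, we obtain
\[
\eps\|\psi(0)\|=\int_0^T\big(u+f,(\cL-\p_t)\psi\big)_{L^2(\R^n)}\,dt-\int_0^T(u\cdot\nabla\psi,u)\,dt.
\]
The last integral is $O(\eps^2)$. Dividing by $\eps$ and letting $\eps\to0$ proves \eqref{claim}.

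Combining \eqref{claim} with the lower bound for $\|\psi(0)\|$, we find constants $c_3,C_3>0$ such that
\[
1+\Theta\ge c(1+T)^{-2}\exp\big(c_3\mu-C_3T\mu^{2\sigma}\big)\quad\text{for all }\mu\ge\mu_*.
\]
If $\sigma<1/2$, or if $\sigma=1/2$ and $T<c_3/C_3$, the right-hand side is unbounded in $\mu$. This proves (2). If $\sigma>1/2$, take $\mu=(c_3/(2C_3T))^{1/(2\sigma-1)}$, which exceeds $\mu_*$ for small $T$. The exponent is then $c_3\mu/2$, and the lower bound in (1) follows.
\end{proof}

\section{Global controllability of the semilinear heat equation}\label{sec:SL}

In this section the setting is scalar. We first use the qualitative Runge approximation to follow a prescribed path in the maximum norm. The feedback then removes the remaining error.

\begin{proof}[Proof of Theorem~\ref{thm:semilinear}]
We may assume that $\eps\le1$. Put $w_0=u_0-\bar u(0)$, $\rho=\|w_0\|_{L^\infty}+1$, and
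\[
G(x,t,z)=g(x,t,\bar u(x,t)+z)-g(x,t,\bar u(x,t)).
\]
We omit $(x,t)$ from the notation. The truncation $\widetilde G(z)=G(\max\{-\rho,\min\{z,\rho\}\})$ is bounded, vanishes at $z=0$, and is globally Lipschitz in $z$, with constant $M$, say.

\step{Step 1. Reduction to an auxiliary problem.}
It suffices to find $F\in L^\infty(\Omega_T)$ and $\phi:[0,T]\to C_c^\infty(B_0)$, Lipschitz for the $C^\ell$ norm, such that
\begin{equation}\label{admissible}
\phi(0)=\phi(T)=0,\qquad F=-\cL\phi\ \text{ in }(\Omega\setminus B)_T,
\end{equation}
and such that the solution, with zero exterior data, of
\begin{equation}\label{weq}
\p_tw+\cL w+\widetilde G(w)=F\ \text{ in }\Omega_T,\qquad w(0)=w_0,
\end{equation}
satisfies
\begin{equation}\label{goal}
|w|\le\|w_0\|_{L^\infty}+\eps,\qquad w(T)=0.
\end{equation}
Indeed, \eqref{goal} implies $\widetilde G(w)=G(w)$. In the exterior case, $u=\bar u+w$ solves \eqref{SL} with $f=\phi$. In the interior case, $u=\bar u+w+\phi$ solves \eqref{SL} with
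\[
h=F+\cL\phi+\p_t\phi+G(w+\phi)-G(w),
\]
which is bounded and vanishes in $(\Omega\setminus B)_T$. In both cases $u$ has the properties stated in the theorem.

\step{Step 2. Approaching the trajectory.}
On $[0,T/2]$, let $\zeta(t)=(1-2t/T)S(t)w_0$. Then $|\zeta|\le\|w_0\|_{L^\infty}$ and $\zeta(T/2)=0$. Moreover, $\zeta$ solves \eqref{weq} with the bounded right-hand side
\[
F_*=-\frac2TS(t)w_0+\widetilde G(\zeta).
\]
Let $\phi$ be given by Corollary~\ref{cor:runge} on $(0,T/2)$, with $q=n+2$ and error $\eps'$. Set $F=F_*$ in $\Omega\cap B$ and $F=-\cL\phi$ in $\Omega\setminus B$. The solution $w$ of \eqref{weq} on $[0,T/2]$ is bounded, because $w_0$, $F$ and $\widetilde G$ are. By Duhamel's formula and \eqref{semigroup},
\[
\|(w-\zeta)(t)\|_{L^\infty}\le C(T)\eps'+M\int_0^t\|(w-\zeta)(r)\|_{L^\infty}\,dr.
\]
Let $\eps_1\in(0,\eps]$ be a number to be fixed below. By Gronwall's inequality, we can choose $\eps'$ so small that
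\[
|w|\le\|w_0\|_{L^\infty}+\eps_1\ \text{ on }[0,T/2],\qquad\|w(T/2)\|_{L^\infty}\le\eps_1.
\]

\step{Step 3. Reaching the trajectory.}
Take the intervals $I_k$ and the gains $a_k$ of Section~\ref{subsec:feedback} for the time $T/2$, and translate them by $T/2$. The number $A$ is chosen below. On $I_k$, continue $w$ by solving \eqref{weq} with
\[
F=-a_kK_kw,\qquad\text{and set}\qquad\phi=a_kR_kw.
\]
On each $I_k$ this problem is globally Lipschitz in $L^2(\Omega)$. By \eqref{RK}, $F=-\cL\phi$ in $\Omega\setminus B$. The energy identity and \eqref{coercive} give $\frac d{dt}\|w\|^2\le(2M-a_k)\|w\|^2$. Since $T_*\le1$, it follows from \eqref{gain} that
\begin{equation}\label{wk}
\|w(t)\|\le e^Me^{-A(\mu_k-\mu_0)}|\Omega|^{1/2}\eps_1\quad\text{for }t\in I_k.
\end{equation}
For the functions $\psi_j$ associated with $\mu_k$, the equation gives
\[
\frac d{dt}(w,\psi_j)=-(w,\cL\psi_j)-(\widetilde G(w),\psi_j)-a_k(K_kw,\psi_j).
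\]
Together with \eqref{Lbound}, \eqref{Phi}, \eqref{RK} and \eqref{gain}, this shows that
\[
\|F\|_{L^\infty(\Omega)}+\|\phi\|_{C^\ell}+\|\p_t\phi\|_{C^\ell}\le(1+M)e^{C_4\mu_k}\|w\|\quad\text{a.e. on }I_k,
\]
where $C_4$ does not depend on $A$. Choose $A=C_4+1$. By \eqref{wk}, the right-hand side is at most $C_5\eps_1e^{-\mu_k}$, where $C_5$ may depend on $M$ and $T$ but not on $k$ or $\eps_1$.

Thus $F$ is bounded, $\phi$ is Lipschitz, and both $\|w(t)\|$ and $\|\phi(t)\|_{C^\ell}$ tend to zero as $t\uparrow T/2+T_*$. Extend $F$ and $\phi$ by zero up to time $T$. Then \eqref{admissible} holds. The solution of \eqref{weq} with this $F$ coincides with $w$ before the time $T/2+T_*$. It vanishes at that time by continuity, and afterwards by uniqueness.

Finally, Duhamel's formula, \eqref{semigroup} and Gronwall's inequality give
\[
\|w(t)\|_{L^\infty}\le e^M(1+C_5)\eps_1\quad\text{for }T/2\le t\le T.
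\]
We fix $\eps_1$ so that this is at most $\eps$. Then \eqref{goal} holds, and the proof is complete.
\end{proof}

\appendix

\section{Compactness of the Galerkin approximations}\label{app}

We include the proof of Lemma~\ref{lem:compact}, which follows the classical argument for $\cL=-\Delta$; see \cite[Chapter III]{Tem77}.

\begin{proof}[Proof of Lemma~\ref{lem:compact}]
After passing to a subsequence, $F_N$ converges weak-$*$ to some $F$.

\step{Step 1. Weak convergence.}
Taking $\psi=u_N$ in \eqref{galerkin} gives \eqref{energy} for $(u_N,F_N)$, with equality and for all $t'\le t$. By \eqref{apriori} and \eqref{equiv}, $u_N$ is bounded in $L^\infty(0,T;H)\cap L^2(0,T;V)$.

Fix $\psi\in\bigcup_N\cV_N$. For large $N$, the pair $(u_N,F_N)$ satisfies \eqref{weak}, and the integrand there is bounded uniformly in $N$ and $t$, because $\cE(u_N,\psi)=(u_N,\cL\psi)$. So the functions $(u_N(\cdot),\psi)$ are uniformly Lipschitz. By the Arzel\`a--Ascoli theorem, a diagonal argument and density, a subsequence satisfies $u_N(t)\rightharpoonup u(t)$ in $H$ for every $t$, where $u$ is weakly continuous and $u(0)=u_0$. The convergence also holds weakly in $L^2(0,T;V)$.

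\step{Step 2. Strong convergence.}
By \eqref{tail},
\[
\|u_N-u\|_{L^2(\Omega_T)}\le\|P_\mu(u_N-u)\|_{L^2(\Omega_T)}+C\mu^{-\sigma}\|u_N-u\|_{L^2(0,T;V)}.
\]
For fixed $\mu$, the first term on the right tends to zero by dominated convergence, since $P_\mu$ has finite rank. Letting $\mu\to\infty$, we obtain $u_N\to u$ in $L^2(\Omega_T)$. Along a further subsequence, $u_N(t')\to u(t')$ in $H$ for almost every $t'$. This also holds for $t'=0$.

\step{Step 3. Passage to the limit.}
The strong convergence allows us to pass to the limit in \eqref{weak} for $\psi\in\bigcup_N\cV_N$. Both sides are continuous in $\psi$ for the $C^\ell$ norm, so \eqref{weak} holds for all $\psi\in\cV$. In the energy equality, $\int_{t'}^t(F_N,u_N)\,dr$ converges to $\int_{t'}^t(F,u)\,dr$, and the left-hand side is weakly lower semicontinuous. This gives \eqref{energy} for every $t'$ at which $u_N(t')$ converges strongly.
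\end{proof}

\end{document}
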